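# The $p$-torsion of determinantal hypertrees in every dimension and at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic behaviour of the $p$-part of the homology of the $d$-dimensional determinantal hypertree for every $d\ge2$ and every prime $p$. It is governed by a combinatorial exponent $\kappa_d(p)$. The limit law is Cohen–Lenstra if $\kappa_d(p)<0$, and a Poisson deformation of Cohen–Lenstra if $\kappa_d(p)=0$. If $\kappa_d(p)>0$, the $p$-rank has order $n^{\kappa_d(p)}$. For $d=p=2$, the remaining case of a problem of Kahle and Newman, we find the limit explicitly. This answers a question of Mészáros and completes the proof of his tightness conjecture.

## 1. Introduction

Fix $d\ge 2$. Call the $d$-subsets of $[n]$ *ridges* and the $(d+1)$-subsets *faces*. A *hypertree* is a complex with complete $(d-1)$-skeleton, $r=\binom{n-1}{d}$ faces, and finite $H_{d-1}$. We identify it with its set of faces. By Kalai's formula [Ka], the weights $|H_{d-1}|^2n^{-\binom{n-2}{d}}$ sum to one. A sample $T=T_n$ from this law is the *determinantal hypertree* [Ly]. Put $X_n=H_{d-1}(T_n;\mathbb Z)$.

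For a finite set $\mathcal P$ of primes, let $X_{n,\mathcal P}$ be the $\mathcal P$-part of $X_n$. The *Cohen–Lenstra law* gives a finite abelian $\mathcal P$-group $G$ mass $c_{\mathcal P}/|\mathrm{Aut}\,G|$, where $c_{\mathcal P}=\prod_{p\in\mathcal P}\prod_{j\ge1}(1-p^{-j})$.

### Previous results

For $d=2$, Kahle and Newman [KN] conjectured that the $p$-part of $X_n$ is asymptotically Cohen–Lenstra. Jung [J] recently proved this for every odd $p$.

Mészáros [M1] disproved it for $p=2$. He conjectured that the $2$-part is nevertheless tight, and asked what its limit should be. He also proved that the $2$-rank is $o(n^2)$ [M2, M3], and classified the graphs that support small cocycles [M4].

For $d\ge3$, the exponential growth rate of $|X_n|$ is known [M5]. I know of no earlier limit law for any $p$-part in these dimensions.

### New results

Let $D$ be the signed incidence matrix, with rows indexed by faces and columns by ridges. The *excess* $\mathrm{ex}(S)$ of a set $S$ of faces is its number of vertices minus $|S|$.

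A *block* is a pair $B=(\Gamma,S)$ of $k\ge1$ ridges and $k$ faces, on any finite vertex set, such that:

- every face of $S$ contains at least two ridges of $\Gamma$;
- the incidence graph on $\Gamma\sqcup S$ is connected;
- $\Delta(B):=|\det D_{S,\Gamma}|\neq0$.

Its *size* is $k$, and $\mathrm{ex}(B):=\mathrm{ex}(S)$. Define
$$\kappa_d(p)=\sup\{\mathrm{ex}(B):\ B\text{ a block},\ p\mid\Delta(B)\}.$$

**Theorem 1.** Let $d\ge2$.

**(a)** Suppose $\kappa_d(p)\le0$ for all $p\in\mathcal P$. Then for every finite abelian $\mathcal P$-group $G$,
$$\lim_{n\to\infty}\mathbb P(X_{n,\mathcal P}\cong G)=\frac{c_{\mathcal P}}{|\mathrm{Aut}\,G|}\;\mathbb E\,|\mathrm{Sur}(G,K)|,\qquad K=\bigoplus_A A^{Z_A^*},$$
and these limits sum to one. Here $A$ runs over the nontrivial abelian $\mathcal P$-groups of order at most $(d+1)^d$. The $Z_A^*$ are independent Poisson variables whose means are given in (12).

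If $\kappa_d(p)<0$ for all $p\in\mathcal P$, then $K=0$ and the limit is Cohen–Lenstra. Otherwise the limit is not Cohen–Lenstra.

**(b)** If $\kappa=\kappa_d(p)>0$, there are $c,C>0$ such that, with probability tending to one,
$$cn^{\kappa}\le\dim H_{d-1}(T_n;\mathbb F_p)\le Cn^{\kappa}.$$

**Corollary 2.**

**(i)** Let $d=2$. Let $t\in(0,\frac12)$ solve $t=e^{2t-2}$, put $s=t/(1-t)$, and set
$$\lambda=-\log(1-2t)-2s-\tfrac23s^3(1-t^3)\approx 0.000545 .$$
For every finite abelian $2$-group $G$ of rank $m$,
$$\lim_{n\to\infty}\mathbb P(X_{n,\{2\}}\cong G)=\frac{\prod_{j\ge1}(1-2^{-j})}{|\mathrm{Aut}\,G|}\;e^{-\lambda}\sum_{z=0}^m\frac{\lambda^z}{z!}\prod_{i=0}^{z-1}(2^m-2^i).$$
In particular the $2$-part is tight. The parts at finitely many distinct primes are asymptotically independent.

**(ii)** For every $d\geq 2$ and every prime $p>(d+1)^d$, the $p$-part of $X_n$ is asymptotically Cohen–Lenstra.

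**(iii)** For $d\ge3$, the $2$-rank of $X_n$ has order $n^{d-2}$ with probability tending to one.

**(iv)** For $d\ge4$, the $3$-part of $X_n$ is not asymptotically Cohen–Lenstra.

The case $d=2$, $\mathcal P=\{p\}$, $p$ odd is Jung's theorem. The limit at $d=p=2$, the joint laws, and the statements for $d\ge3$ are new.

### Method and credit

We follow the moment scheme of Wood [W2], which is also used by Yan [Y]. Homomorphisms to $G$ are tested against the additive characters of $G$. The equidistributed ones ("codes") give the main term, and the others are sorted by the subgroup on which they concentrate. For hypertrees the non-codes need not be negligible, and we compute their contribution.

Several tools are adapted from the two-dimensional literature. Lemma 3, the determinant expansion and cycle count of Section 6, and the Hölder argument of Lemma 13 have counterparts in [J]. Section 5 replaces the graphon fixed-point argument of [M3, J]. The pentagon block and the supports in Lemma 6 are due to Mészáros [M1, M4].

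The main additional ingredients are a count of sparse cocycles for all $d$ and $G$ (Section 4), a structure theorem for all $d$ (Section 5), and moments conditioned on the blocks of $T$ (Section 7).

## 2. Preliminaries

Throughout, $G$ is a finite abelian group and $n$ is large. Constants $c,C>0$ depend only on fixed parameters.

A *cochain* is an alternating function $f:[n]^d\to G$, vanishing on tuples with a repeated entry. Its support is a set of ridges. Its *class* $[f]$ is its coset modulo coboundaries, and its *weight* $\mathrm{wt}(f)$ is the least support size in that class.

Let $Y_f$ be the set of faces on which $\delta f=0$, and put $P_f=\mathbb P(T\subseteq Y_f)$. Then
$$\mathrm{Hom}(X_n,G)=H^{d-1}(T;G)=\{[f]:T\subseteq Y_f\}.$$

Write $x^{i\to w}$ for the tuple $x$ with its $i$th entry replaced by $w$, and $x_{-i}$ for $x$ with that entry deleted. Then
$$\delta f(w,x)=f(x)-\sum_{i=1}^d f(x^{i\to w}),\tag{1}$$
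and the sum is the coboundary of $f(w,\cdot)$. This has three consequences.

- **(F1)** Each class has exactly one representative vanishing on all ridges through a given vertex $w$, namely $\delta f(w,\cdot)$. So there are $|G|^r$ classes. Distinct cochains with support smaller than $n/(2d)$ lie in distinct classes, and each has minimal support in its class.
- **(F2)** Averaging over $w$ gives $\mathrm{wt}(f)\le(d+1)|\mathrm{supp}\,\delta f|/n$, as in [MW].
- **(F3)** If $|\Gamma|<n/d$, the columns of $D_{T,\Gamma}$ are linearly independent. Indeed, real cocycles of $T$ are coboundaries, and $\Gamma$ misses a vertex.

We use the Loomis–Whitney inequality: for $j\ge2$ and $g:[n]^{j-1}\to[0,1]$,
$$\mathbb E_{x\in[n]^j}\prod_{i=1}^j g(x_{-i})\le(\mathbb E g)^{j/(j-1)}.\tag{2}$$
In particular, a set of $m$ ridges contains the full boundary of at most $Cm^{1+1/d}$ faces.

Two ridges are *adjacent* if their union is a face. The matrix $\Pi=n^{-1}D^{\mathsf T}D$ is an orthogonal projection of rank $r$. Its entries are $1-d/n$ on the diagonal, $\pm1/n$ at adjacent ridges, and $0$ elsewhere. The process $T$ is determinantal with kernel $n^{-1}DD^{\mathsf T}$ [Ka, Ly]. Hence, for any set $S$ of faces and any complex numbers $a_\tau$,
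$$\mathbb P(S\subseteq T)\le\Big(\frac{d+1}n\Big)^{|S|},\tag{3}$$
$$\mathbb E\prod_{\tau\in T}(1+a_\tau)=\det\big(I+n^{-1}D^{\mathsf T}\mathrm{diag}(a)D\big).\tag{4}$$

**Lemma 3.** Let $Y$ be a set of faces, $L$ a set of ridges, and $J$ the coordinate projection onto the ridges outside $L$. Write $D_Y$ for the rows of $D$ in $Y$. Then
$$\mathbb P(T\subseteq Y)\,(\det\Pi_{L,L})^2=\det\big(n^{-1}D_Y^{\mathsf T}D_Y+J(I-\Pi)J\big).$$

*Proof.* Write $I-\Pi=UU^{\mathsf T}$, where $U$ has orthonormal columns. Write $n^{-1}D_Y^{\mathsf T}D_Y=WW^{\mathsf T}$, where $W$ has $r$ columns, all in the range of $\Pi$. By (4), $\mathbb P(T\subseteq Y)=\det[W\ U]^2$. The right side of the lemma equals
$$\det[W\ JU]^2=\det[W\ U]^2\det(U^{\mathsf T}JU)^2.$$
Finally, $\det(U^{\mathsf T}JU)=\det\Pi_{L,L}$ by Sylvester's identity. ∎

Let $|\Gamma|=|S|=k<n/d$. Call $(\Gamma,S)$ *present* if the faces of $T$ containing a ridge of $\Gamma$ are exactly those of $S$. Let $F$ be the set of all faces containing a ridge of $\Gamma$. When $S\subseteq F$, (F3) shows that presence is the event $T\subseteq Y_{(\Gamma,S)}:=S\cup F^c$.

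**Lemma 4.** For fixed $k$ and nonsingular $D_{S,\Gamma}$,
$$\mathbb P\big((\Gamma,S)\text{ is present}\big)=(1+o(1))\,(\det D_{S,\Gamma})^2e^{-dk}n^{-k}.$$

*Proof.* Apply Lemma 3 with $L=\Gamma$, noting that $\det\Pi_{\Gamma,\Gamma}\to1$. The $\Gamma$-block of the matrix has determinant $n^{-k}(\det D_{S,\Gamma})^2$. Since $D_{S,\Gamma}$ is invertible, the Schur complement is $I-Q$, where $Q=n^{-1}D_{F,\Gamma^c}^{\mathsf T}D_{F,\Gamma^c}$.

The matrix $D_{F,\Gamma^c}$ has at most $d$ nonzero entries per row and at most $k$ per column. Thus $\|Q\|\le dk/n$. Also $\operatorname{tr}Q=dk+O(1/n)$. So $\det(I-Q)\to e^{-dk}$. ∎

## 3. Blocks

A block $(\Gamma,S)$ *carries* $f$ if $\mathrm{supp}f=\Gamma$ and $\delta f=0$ on $S$. If $B$ carries a $G$-valued cochain, then $\gcd(\Delta(B),|G|)>1$.

**Lemma 5.**

(i) Let $(\Gamma,S)$ be a block and let $S_1,S_2\subseteq S$ be nonempty. Then $\mathrm{ex}(S)\le\mathrm{ex}(S_1)$. If $S_1,S_2$ are vertex-disjoint, then $\mathrm{ex}(S)\le\mathrm{ex}(S_1)+\mathrm{ex}(S_2)-d$.

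(ii) Suppose $f$ has support $\Gamma$, $\delta f=0$ on $S$, and $D_{S,\Gamma}$ has independent columns. Then for some $S'\subseteq S$, the components of $(\Gamma,S')$ are blocks carrying the restrictions of $f$.

(iii) If $p\mid\Delta(B)$, then some block of excess at least $\mathrm{ex}(B)$ carries an $\mathbb F_p$-valued cochain.

*Proof.* (i) Build $S$ from $S_1$ by adding faces one at a time, each sharing a ridge with an earlier face. Each adds at most one vertex. In the vertex-disjoint case, the first face of $S_2$ to be added already has $d$ vertices present. So the faces of $S_2$ together add at most $\mathrm{ex}(S_2)+|S_2|-d$ vertices.

(ii) Choose $S'$ with $D_{S',\Gamma}$ square and nonsingular. Its components are then square and nonsingular. A face with $\delta f=0$ cannot contain exactly one ridge of $\Gamma$.

(iii) Apply (ii) to a nonzero kernel vector modulo $p$, and use (i). ∎

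### Exploration

Let $(\Gamma,S)$ be connected with $|\Gamma|=|S|$. Start either with one *discovered* ridge, or with one *listed* face whose $b_0$ ridges in $\Gamma$ are discovered. Treat the discovered ridges in order of discovery, breaking ties lexicographically.

To treat $\sigma$, list in some order all unlisted faces of $S$ containing $\sigma$. Listing one face is a *step*. It discovers the $b\ge0$ undiscovered ridges of $\Gamma$ in that face. A step is *closing* if its face contains a previously discovered ridge other than $\sigma$. It is *old* if its face has no new vertex. Closing steps are old.

Counting ridges gives
$$\sum_{\text{steps}}(b-1)=-1\ \text{ from a ridge},\qquad \sum_{\text{steps}}(b-1)=1-b_0\ \text{ from a face}.\tag{5}$$
Counting vertices shows that an exploration from a ridge has exactly $d-\mathrm{ex}(S)$ old steps.

Deleting the closing faces turns the incidence graph into a forest. So a perfect matching of the incidence graph is determined by the partners of the closing faces. Therefore
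$$|\det D_{S,\Gamma}|\le(d+1)^{\#\text{closing steps}}.\tag{6}$$

**Lemma 6.** Let $d=2$. The blocks of excess at least $0$ that carry a cochain are exactly those obtained as follows.

Take a connected unicyclic graph $\Gamma$ whose cycle is odd. At each vertex $x$, choose a spanning tree $\mathrm{Lk}_x$ on the set of edges at $x$, never linking two edges of a $3$-cycle. Let $S$ consist of the triangles spanned by linked edges.

Such a block has excess $0$, and $\mathbb Z^\Gamma$ modulo the rows of $D_{S,\Gamma}$ is $\mathbb Z/2$.

*Proof.* Let a block of size $k$ with $v\ge k$ vertices carry $f$. Call a triangle of $S$ *full* if all three of its edges are in $\Gamma$. Suppose there are $u$ full triangles, spanning $v'$ vertices.

An exploration from a ridge has at most two closing steps, and every step with $b=0$ is closing. By (5), at most one step has $b=2$. A full triangle is closing or has $b=2$, so $u\le3$.

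Let $\mathrm{Lk}_x$ link two edges of $\Gamma$ at $x$ when they span a triangle of $S$. These graphs have $2k$ nodes and $k+2u$ links in total. A link between $xy$ and $xy'$ forces $f(x,y)=f(x,y')$ if its triangle is not full, and $f(x,y)\ne f(x,y')$ if it is full. So no cycle in $\mathrm{Lk}_x$ has exactly one full link. A cycle with no full link would give a dependence among the rows of $D_{S,\Gamma}$.

Deleting all but one full link at each of the $v'$ vertices therefore leaves forests. Hence $k+2u-(3u-v')\le2k-v$, that is,
$$0\le v-k\le u-v'.$$
For $1\le u\le3$ we have $v'>u$. So $u=0$, $v=k$, and every $\mathrm{Lk}_x$ is a tree. In particular $\Gamma$ is unicyclic.

Over any abelian group, the kernel vectors are now given by $f(x,y)=\varphi(x)$, where $\varphi(x)=-\varphi(y)$ on every edge. Nonsingularity means that the cycle is odd. The kernel is then the $2$-torsion of the coefficient group, so the quotient is $\mathbb Z/2$. The same computation proves the converse. ∎

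**Proposition 7.** We have:

- $\kappa_d(p)\le d-2$, with equality for $p=2$;
- $\kappa_d(p)<0$ for $p>(d+1)^d$;
- $\kappa_2(p)<0$ for odd $p$;
- $\kappa_d(3)\ge d-4$.

*Proof.* By (6), $\Delta(B)\le(d+1)^{d-\mathrm{ex}(B)}$, which gives the second claim. The third follows from Lemmas 5(iii) and 6.

Suppose $\mathrm{ex}(B)\ge d-1$, and explore from a ridge. There is at most one old step. By (5), one step has $b=0$, and each other step discovers a single ridge $\sigma-x+w$ with $w$ new. Colour the starting ridge with $d$ colours, and give $w$ the colour of $x$. Every ridge of $\Gamma$ is then rainbow.

Assign to an ordered rainbow ridge the sign of its colour permutation. A face containing a rainbow ridge contains exactly two, and their contributions to the coboundary cancel. This gives a nonzero real kernel vector of $D_{S,\Gamma}$, a contradiction.

Adding one new vertex to every ridge and face raises both $d$ and the excess by one, and preserves $\Delta$. So it suffices to give two blocks for $d=2$. The pentagon of Lemma 6 has $\Delta=2$ and excess $0$. For $p=3$, take
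$$\Gamma=\{12,23,31,14,54,53,26,76,71\},$$
$$S=\{123,124,145,345,235,236,267,167,137\}.$$
The last eight triangles force one common value $g$ on the nine edges, oriented as written. The first then gives $3g=0$. So $\Delta=3$, and the excess is $-2$. ∎

## 4. Cocycles of small weight

A *kernel* $\nu$ assigns to each ridge $\sigma$ a probability law $\nu(\sigma,\cdot)$ on $G$. Let $\mu_f(\sigma,\cdot)$ be the law of $\sum_if(\sigma^{i\to w})$ for uniform $w\in[n]$, and put $q_f(\sigma)=\mu_f(\sigma,f(\sigma))$.

By (1), exactly $n(1-q_f(\sigma))$ faces through $\sigma$ have $\delta f\ne0$. So when $Y=Y_f$, the positive semidefinite matrix of Lemma 3 has diagonal entries $q_f(\sigma)$ outside $L$. The Hadamard–Fischer inequality and the Cauchy–Binet formula give
$$P_f\,(\det\Pi_{L,L})^2\le n^{-|L|}\sum_{S\subseteq Y_f,\ |S|=|L|}(\det D_{S,L})^2\prod_{\sigma\notin L}q_f(\sigma).\tag{7}$$

**Lemma 8.** For each $k\geq1$ there is a family $\mathcal V_k$ of at most $\exp(Ckn^{-1/2}\log n)$ kernels with the following property. For every $f$ with $|\mathrm{supp}f|\le k$, some $\nu\in\mathcal V_k$ satisfies
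$$\mu_f\le(1+|G|n^{-1/5})\,\nu\quad\text{pointwise}.\tag{8}$$

*Proof.* Sample $m=\lceil\sqrt n\rceil$ independent uniform vertices $w_j$, and let $\hat\mu$ be the resulting empirical version of $\mu_f$. By Hoeffding's inequality, $|\hat\mu-\mu_f|\le n^{-1/5}$ everywhere with probability $1-o(1)$. By Markov's inequality, with probability at least $1/2$ the cochains $f(w_j,\cdot)$ have total support size at most $2dmk/n$. Fix a sample with both properties.

The list of these cochains determines $\hat\mu$, and there are at most $(1+|G|mn^{d-1})^{2dmk/n}$ such lists. Take $\nu=(\hat\mu+n^{-1/5})/(1+|G|n^{-1/5})$. ∎

Let $\kappa(G)$ be the maximum of $0$ and the numbers $\kappa_d(p)$ for $p$ dividing $|G|$.

**Proposition 9.** There are $\varepsilon_0,c,C>0$ such that, for $1\le k\le\varepsilon_0n^d$,
$$\sum_{[f]:\ \mathrm{wt}(f)=k}P_f\le\exp\big(Cn^{\kappa(G)}-ck\big).$$

*Proof.* Write $\kappa=\kappa(G)$. Fix $\zeta>0$ with $3(d+1)^2|G|^{d+1}\sqrt\zeta\le1/10$, and put $\eta=\zeta/(2^dd^2)$. Let $f$ have minimal support $\Gamma$ in its class, with $|\Gamma|=k$.

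**Step 1: heavy ridges.** For a vertex set $\rho$, let $\deg\rho$ count the ridges of $\Gamma$ containing it. Call $\rho$ *heavy* if $|\rho|<d$ and $\deg\rho\ge(\eta n)^{d-|\rho|}$. Let $\mathcal H$ be the set of all ridges that contain a heavy set.

There are at most $\binom djk(\eta n)^{j-d}$ heavy $j$-sets. Hence $|\mathcal H|\le Ck$, and for given $k$ there are at most $\exp(Ck\log n/n)$ possibilities for $\mathcal H$. We claim that
$$\text{each }\sigma\notin\mathcal H\text{ is adjacent to at most }\zeta n\text{ ridges of }\Gamma\cup\mathcal H.\tag{9}$$
Such a neighbour $\sigma-x+w$ contains a set $\rho+w$ with $\rho\subsetneq\sigma$ and $\deg(\rho+w)\ge(\eta n)^{d-|\rho|-1}$. The set $\rho$ is not heavy, and $\sum_{w\notin\rho}\deg(\rho+w)\le d\deg\rho$. So each $\rho$ allows at most $d\eta n$ vertices $w$. Summing over $\rho$ and $x$ proves (9).

**Step 2: a bound for one cochain.** Write $f=h+\ell$, where $h$ is the restriction of $f$ to $\mathcal H$, and $\ell$ has support $L=\Gamma\setminus\mathcal H$. Define
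$$\Lambda=n^{-1}\#\{(\sigma,\tau):\ \sigma\subset\tau,\ \sigma\notin\mathcal H,\ \delta h(\tau)\ne0\}.$$
This number depends only on $(\mathcal H,h)$.

By (F2), at least $nk/(d+1)$ faces have $\delta f\ne0$. At most $n|L|$ of them contain a ridge of $L$. At most $Ck^{1+1/d}$ have all their ridges in $\mathcal H$. The rest number at most $n\Lambda$. For small $\varepsilon_0$ we obtain
$$\Lambda+|L|\ge k/(2d+2).\tag{10}$$

Next we count pairs $\sigma\subset\tau$ with $\sigma\notin\mathcal H\cup L$ and $\delta f(\tau)\ne0$. By (9), at most $\zeta n|L|$ faces with $\delta h\neq0$ contain a ridge of $L$. So at least $n\Lambda-(d+1)\zeta n|L|$ of the pairs defining $\Lambda$ qualify.

In addition, each ridge of $L$ lies in at least $n-d-\zeta n$ faces containing no other ridge of $\mathcal H\cup L$. Each such face gives $d$ further pairs. Thus
$$\sum_{\sigma\notin\mathcal H\cup L}(1-q_f(\sigma))\ge\Lambda+(d-\tfrac1{40})|L|.$$

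By (9), $I-\Pi_{L,L}$ has norm at most $1/2$. Its trace is $d|L|/n$, so $\det\Pi_{L,L}\ge e^{-2d|L|/n}$. Put $\alpha_0=e^{1/10-d}$. Combining these bounds with (7) and (10) gives
$$P_f\le e^{-k/(40d+40)}\,e^{-0.95\Lambda}\prod_{\sigma\in\mathcal H}q_f(\sigma)\sum_{S\subseteq Y_f,\ |S|=|L|}\Big(\frac{\alpha_0}n\Big)^{|L|}(\det D_{S,L})^2.\tag{11}$$

**Step 3: summing over $\ell$.** Fix $(\mathcal H,h)$. Call $(\ell,S)$ *admissible* if:

- $L=\mathrm{supp}\,\ell$ is disjoint from $\mathcal H$;
- each ridge of $L$ is adjacent to at most $\zeta n$ ridges of $L\cup\mathcal H$;
- $D_{S,L}$ is square and nonsingular;
- $\delta(h+\ell)=0$ on $S$.

Its *mass* is $(\alpha_0/n)^{|L|}(\det D_{S,L})^2$. Components of admissible pairs are admissible, and mass is multiplicative over components. We show that the connected pairs have total mass at most $0.9\Lambda+Cn^\kappa$. It then follows that all admissible pairs have total mass at most $\exp(0.9\Lambda+Cn^\kappa)$.

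Explore a connected pair $(L,S)$. The *transcript* records the start and, for each treated ridge $\sigma$, its ordered list of $m_\sigma$ steps. It includes the faces, the discovered ridges, and their $\ell$-values, so it determines the pair. For a given pair and start, the numbers $\prod_\sigma1/m_\sigma!$ sum to one over all transcripts: they are the probabilities obtained by choosing each order uniformly.

We sort the steps into three kinds and give each a price. A step is *constrained* if it is closing or its face contains a ridge of $\mathcal H$. Any other step has $b\ge1$, because $\delta(h+\ell)=0$ on its face. It is *plain* if $b=1$, in which case the new value is forced. It is *branching* if $b\ge2$.

| Kind | Choices given the past, at most | Price |
|---|---|---|
| plain | $dn$ | $1/n$ |
| branching | $\lvert G\rvert^dn$ | $\zeta^{1/2}/n$ |
| constrained | $\lvert G\rvert^d\zeta n$ | $(d+1)^2\zeta^{-1/2}/n$ |

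Suppose there are $u$ constrained and $u'$ branching steps. By (5), $u\ge u'$, and $u\ge u'+1$ when $b_0\ge2$. By (6), the product of the prices is therefore at least $(\det D_{S,L})^2n^{-\#\text{steps}}$. When $b_0\ge2$, it is at least $\zeta^{-1/2}$ times this.

Put $\alpha_1=e^{-11/10}/d$. Then $\alpha_1>\alpha_0$ for every $d\ge2$. The *value* of a transcript is $\prod_\sigma(\alpha_1/m_\sigma!)$ times the product of its prices.

*Claim.* Suppose that, given any past, the available steps split into some steps with $b=1$ of total price at most $d$, and a remainder of total price at most $1/10$. Then the transcripts with a given start have total value at most $1/d$.

To prove this, multiply the price of each step by $d^{-b}$, and the factor of each treated ridge by $d$. This multiplies each value by at least $d$, since at least one ridge is discovered at the start. All ways of treating the next ridge now have total factor at most
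$$d\alpha_1\sum_{m\ge0}\frac{(11/10)^m}{m!}=1.$$
The modified values are thus probabilities of disjoint outcomes of a random process, so they sum to at most one. This proves the claim. The prices in the table satisfy its hypothesis.

First consider connected pairs having a face with $\delta h\ne0$, and start from such a face. There are at most $n\Lambda$ starts with $b_0=1$, since the value of $\ell$ is forced. There are at most $|G|^{d+1}n\Lambda$ other starts. The starting face contributes a factor $1/n$. So these pairs have total mass at most
$$d^{-1}\big(1+|G|^{d+1}\sqrt\zeta\big)\Lambda\le0.9\Lambda.$$

In every other connected pair, $(L,S)$ is a block carrying $\ell$, so its excess is at most $\kappa$. Fix its size $j$, and start from a ridge. There are at most $|G|n^d$ starts, and each exploration has at least $d-\kappa$ old steps.

At any moment, at most $j|G|^d$ old steps are available. Multiply the prices of the first $d-\kappa$ old steps by $\zeta n/j$. The available steps so repriced have total price at most $(d+1)^2|G|^d\sqrt\zeta$. If we count them in the remainder, the claim still applies. Hence these pairs have total mass at most
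$$|G|n^d\sum_{j\ge1}\Big(\frac{j}{\zeta n}\Big)^{d-\kappa}\Big(\frac{\alpha_0}{\alpha_1}\Big)^j\le Cn^\kappa .$$

**Step 4: summing over $h$.** By Lemma 8, some $\nu\in\mathcal V_k$ satisfies
$$\prod_{\sigma\in\mathcal H}q_f(\sigma)\le e^{Ckn^{-1/5}}\prod_{\sigma\in\mathcal H}\nu(\sigma,h(\sigma)).$$
Fix $(\mathcal H,\nu,h)$ and sum (11) over $\ell$ using Step 3. The factor $e^{-0.95\Lambda}$ absorbs $e^{0.9\Lambda}$. Next sum over $h$; the product of the $\nu(\sigma,h(\sigma))$ sums to one. Finally, there are at most $\exp(Ckn^{-1/2}\log n)$ pairs $(\mathcal H,\nu)$. For large $n$, the factor $e^{-k/(40d+40)}$ absorbs these losses. ∎

## 5. The type of a cocycle

For a character $\chi$ of $G$, put
$$\beta_\chi(f)=\mathbb E_{x\in[n]^d}\big|\mathbb E_{w\in[n]}\,\chi(\delta f(w,x))\big|.$$
Fix a small $\varepsilon>0$. For $H\le G$, say that $[f]$ has *type $H$* if

- $\mathrm{wt}(f\bmod H)\le\varepsilon n^d$, and
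- $\beta_\chi(f)\le\varepsilon$ for every $\chi$ that is nontrivial on $H$.

The classes of type $G$ are our codes. The first condition gives $\beta_\chi(f)\ge1-C\varepsilon$ whenever $\chi$ is trivial on $H$. So a class has at most one type.

**Proposition 10.** The sum of $P_f$ over classes with no type is at most $e^{-cn^d}$.

*Proof.* By (7) with $L=\emptyset$, we have $P_f\le\prod_\sigma q_f(\sigma)$. Apply Lemma 8 with $k=\binom nd$. Up to a factor $e^{o(n^d)}$, it suffices to fix a kernel $\nu$, draw the values $f(\sigma)$ independently from $\nu(\sigma,\cdot)$, and bound the probability that (8) holds and $f$ has no type.

Fix $\theta>0$, small in terms of $\varepsilon$. For a character $\chi$, put $F=\chi\circ f$ and $V(x)=\mathbb E_\nu F(x)$. Norms below use the uniform probability measure on $[n]^d$. With probability $1-e^{-cn^d}$, for all $\chi$:

(A) $\big|\mathbb E_x(F-V)(x)\prod_iu_i(x_{-i})\big|\le\theta$ for all functions $u_i$ with $|u_i|\le1$;

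(B) $\|F-V\|_2^2\le1-\|V\|_2^2+\theta$.

Both follow from Hoeffding's inequality. For (A), take a union bound over a net of $e^{O(n^{d-1})}$ tuples $(u_i)$. We show that (A), (B) and (8) force $f$ to have a type.

Define $\mathcal AF(x)=\mathbb E_w\prod_iF(x^{i\to w})$. Then (8) gives $\|V-\mathcal AF\|_\infty=o(1)$, and (1) gives $\beta_\chi(f)=\|\mathcal AF\|_1$.

Moreover, $\|\mathcal AF-\mathcal AV\|_1\le d\theta$. To see this, test against a function $u(x)$ with $|u|\le1$, and replace $F$ by $V$ one factor at a time. In the $i$th replacement, fix $x_i$ and use $y=x^{i\to w}$ as the variable. Then $u(x)$ does not depend on $y_i$, and for $j\ne i$ the $j$th factor does not depend on $y_j$. So (A) applies.

The function $|V|$ is symmetric. Put $a(w)=\mathbb E\,|V(w,\cdot)|$ and $\bar a=\mathbb E a=\|V\|_1$. By (2),
$$\bar a\le\|\mathcal AV\|_1+(d+1)\theta\le\mathbb E\,a^{d/(d-1)}+(d+1)\theta.$$
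Since $1-a^{1/(d-1)}\ge(1-a)/(d-1)$, this gives $\mathbb E\,a(1-a)\le d^2\theta$.

The function $g(w,w')=\mathbb E\,|V(w,w',\cdot)|$ takes values in $[0,1]$, and both its marginals equal $a$. Average the inequality
$$a(w)(1-a(w'))\le a(w)(1-g(w,w'))+g(w,w')(1-a(w'))$$
over $w,w'$. This gives $\bar a(1-\bar a)\le2d^2\theta$. So one of two cases holds.

1. $\bar a\le4d^2\theta$. Then $\beta_\chi(f)\le C\theta$.
2. $\bar a\ge1-4d^2\theta$. Then (B) gives $\|F-\mathcal AF\|_1\le C\sqrt\theta$. Hence $\mathbb E_{w,x}\chi(\delta f(w,x))=\mathbb E\,F\,\overline{\mathcal AF}=1-O(\sqrt\theta)$. So $\chi(\delta f)=1$ outside a fraction $O(\sqrt\theta)$ of all tuples.

For small $\theta$, a product of two characters in case 2 cannot be in case 1. So the characters in case 2 form the annihilator of a subgroup $H$. Thus $\delta f\in H$ outside a fraction $O(\sqrt\theta)$ of the faces. By (F2), $f$ has type $H$. ∎

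## 6. Counting codes

A *core* is a set of faces in which no ridge lies in exactly one face. The support of a $d$-cycle is a core, and a union of cores is a core.

**Lemma 11.** For every $A\ge1$ there is $\gamma>0$ such that
$$\sum_{S\text{ a core},\ |S|\le2\gamma n^d}(A/n)^{|S|}=O(1).$$
The sum is $o(1)$ when restricted to nonempty cores containing no boundary of a $(d+1)$-simplex.

*Proof.* Join two faces when they share a ridge. Components of cores are cores, so by exponentiating it suffices to treat connected cores. Let $S$ be one, with $t$ faces.

Its graph has minimum degree at least $3$. By Kleitman and West [KW], such a graph has a spanning tree with at least $t/4$ leaves. Choose a maximal set of leaves whose deletion keeps every ridge of $S$ covered. Each remaining leaf is then the only cover of some ridge of a deleted face. So at least $i=\lceil t/(4d+8)\rceil$ faces were deleted. Delete exactly $i$ of them.

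The remaining set is connected, so it has at most $n^{d+1}(Cn)^{t-i-1}$ possibilities. By (2), the deleted faces then have at most $\binom{Ct^{1+1/d}}{i}\le(Ct^{1/d})^i$ possibilities. Put $a=1/(8d(d+2))$. For small $\gamma$, connected cores of size $t\le2\gamma n^d$ therefore contribute at most
$$n^d(CA)^t(t/n^d)^{2at}\le n^d(t/n^d)^{at}.$$
For $t\ge4/a$ this is at most $n^{-d}t^2(2\gamma)^{at/2}$, and these terms sum to $o(1)$.

For bounded $t$, each isomorphism type contributes $O(n^{\mathrm{ex}(S)})$. Fix $\tau\in S$. For each $x\in\tau$, choose another face $\tau_x=\tau-x+w_x$ of $S$. A vertex $u\in\tau$ lies in $\tau$ and in all $\tau_x$ with $x\ne u$. So every vertex has degree at least $d+1$, and $\mathrm{ex}(S)\le0$.

If $\mathrm{ex}(S)=0$, these are all the faces through $u$. For distinct $x,y,u\in\tau$, the ridge $\tau-x-y+w_x$ needs a second face, and this can only be $\tau_y$. So all the $w_x$ coincide, and $S$ contains the boundary of a simplex. ∎

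Take $\gamma$ from Lemma 11 with $A=3(d+1)|G|^2$. Put
$$\mathcal N=\sum|G|^{|S|},$$
summed over nonempty cores $S\subseteq T$ with $|S|\le\gamma n^d$. A hypertree contains no boundary of a $(d+1)$-simplex. Grouping pairs of cores by their union and using (3) gives $\mathbb E\mathcal N^2\to0$.

**Proposition 12.** Let $\varepsilon$ be sufficiently small and let $H\le G$. Let $\bar f$ be a $G/H$-valued cochain of weight at most $\varepsilon n^d$. Let $R(\bar f)$ count the classes of type $H$ in $H^{d-1}(T;G)$ that reduce to $[\bar f]$. If $Y\subseteq Y_{\bar f}$ omits at most $n^d$ faces of the complete complex, then
$$\big|\mathbb E[(R(\bar f)-1)\mathbf 1_{T\subseteq Y}]\big|\le\mathbb E[\mathcal N\mathbf 1_{T\subseteq Y}]+e^{-cn^d},$$
uniformly in $\bar f$ and $Y$.

*Proof.* Fix a lift $f_0$ of $\bar f$, and let $f=f_0+h$ with $h$ a uniform $H$-valued cochain. By (F1), $[f]$ is uniform among the $|H|^r$ classes reducing to $[\bar f]$. Put
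$$\xi_\tau=|H|\mathbf 1_{\delta f(\tau)=0}-\mathbf 1_{\delta f(\tau)\in H}=\frac{|H|}{|G|}\sum_{\chi|_H\ne1}\chi(\delta f(\tau)),$$
$$\Phi(t)=\mathbb E_T\Big[\mathbf 1_{T\subseteq Y}\prod_{\tau\in T}(1+t\xi_\tau)\Big]=\sum_je_jt^j.$$
Let $\mathcal E$ be the event that $f$ has type $H$. Since $|T|=r$,
$$\mathbb E[R(\bar f)\mathbf 1_{T\subseteq Y}]=\mathbb E_h[\mathbf 1_{\mathcal E}\Phi(1)].$$

*High degrees.* By (4), $\Phi(t)=\det(I+M)$ with $M=n^{-1}D^{\mathsf T}\mathrm{diag}(a)D$, where $a_\tau=t\xi_\tau$ on $Y$ and $a_\tau=-1$ off $Y$. Let $|t|=2$.

In each row of $M$, the squared moduli of the off-diagonal entries sum to $O(1/n)$. On $\mathcal E$, the character formula for $\xi_\tau$ gives $\sum_\sigma|M_{\sigma\sigma}|\le C\varepsilon n^d+O(n^{d-1})$. Hadamard's inequality then gives $|\Phi(t)|\le e^{C\varepsilon n^d}$, with $C$ independent of $\varepsilon$.

By Cauchy's estimate, $|e_j|\le2^{-j}e^{C\varepsilon n^d}$ on $\mathcal E$. For $\varepsilon$ small in terms of $\gamma$, we may therefore replace $\Phi(1)$ by $\Phi_0=\sum_{j\le\gamma n^d}e_j$, at a cost of $e^{-cn^d}$.

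*Low degrees.* On $Y$ we have $\xi_\tau=\sum_{\psi\in\hat H\setminus\{1\}}\psi(\delta f(\tau))$. Hence
$$\Phi_0=\sum_z\mathbb P(\mathrm{supp}\,z\subseteq T\subseteq Y)\prod_{\tau\in Y} z_\tau(\delta f(\tau)),$$
where $z$ runs over $\hat H$-valued chains on $Y$ with support size $|z|\le\gamma n^d$. The product has mean zero over $h$ unless $z$ is a cycle. Therefore
$$|\mathbb E_h\Phi_0-\mathbb P(T\subseteq Y)|\le\mathbb E[\mathcal N\mathbf 1_{T\subseteq Y}].$$

Similarly, (3) gives
$$\mathbb E_h|\Phi_0|^2\le\sum_{z-z'\text{ a cycle}}\Big(\frac{d+1}n\Big)^{|z|+|z'|}.$$
Fix $z-z'$ and sum one face at a time. A face in its support contributes at most $|G|(d+1)/n$. Every other face contributes $1+O(n^{-2})$. Lemma 11 now gives $\mathbb E_h|\Phi_0|^2\le e^{O(n^{d-1})}$.

*Removing $\mathcal E$.* Let $\chi$ be nontrivial on $H$, and let $x$ have distinct entries. Given $f(x)$, the variables $\chi(\delta f(w,x))$ with $w\notin x$ are independent and centred. So $\mathbb E_h\beta_\chi(f)=O(n^{-1/2})$.

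Changing $h$ on one ridge changes $\beta_\chi(f)$ by $O(n^{-d})$. The bounded differences inequality gives $\mathbb P_h(\mathcal E^c)\le e^{-cn^d}$. By Cauchy–Schwarz, $\mathbb E_h[\mathbf 1_{\mathcal E^c}|\Phi_0|]\le e^{-c'n^d}$. ∎

## 7. Proof of Theorem 1

**Lemma 13.** For every $G$ and every integer $m\ge1$, we have $\mathbb E|\mathrm{Hom}(X_n,G)|^m\le\exp(Cn^{\kappa(G)})$.

*Proof.* By a composition series and Hölder's inequality, it suffices to treat $W=|\mathrm{Hom}(X_n,\mathbb F_p)|$. Let $U$ count the classes in $H^{d-1}(T;\mathbb F_p)$ of weight at most $\varepsilon n^d$. For small $\varepsilon$, Proposition 9 applied to $\mathbb F_p^m$ gives $\mathbb EU^m\le\exp(Cn^{\kappa(\mathbb F_p)})$.

Now $W^m=|H^{d-1}(T;\mathbb F_p^m)|$. By Propositions 10 and 12, the expected number of classes with no type or with type $\mathbb F_p^m$ is $1+o(1)$. For any other class, some nontrivial linear combination of its coordinates is counted by $U$. Thus
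$$\mathbb EW^m\le2+p^m\,\mathbb E[UW^{m-1}].$$
Since $W\ge1$, Hölder's inequality gives $\|W\|_m\le2+p^m\|U\|_m$. ∎

### Proof of part (b)

The upper bound follows from Lemma 13 and Markov's inequality.

For the lower bound, fix a block of size $k$ and excess $\kappa$ with $p\mid\Delta$. Let $N$ count its present copies. By Lemma 4, $\mathbb EN\sim c_0n^\kappa$ for some $c_0>0$, and vertex-disjoint pairs contribute $(1+o(1))(\mathbb EN)^2$ to $\mathbb EN^2$.

By Lemma 5(i), two intersecting copies share more vertices than faces. By (3), such pairs contribute $O(n^{2\kappa-1})$. So $N\ge c_0n^\kappa/2$ with probability tending to one.

A ridge lies in the set $\Gamma$ of only $O(1)$ present copies. Indeed, these copies are reached from it by walks of length at most $k$ through ridges of degree at most $k$ in $T$. So we can select $cn^\kappa$ present copies with disjoint sets $\Gamma$. Some vertex is avoided by at least half of them.

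Each copy in this half supports a nonzero $\mathbb F_p$-cocycle of $T$. By (F1), these cocycles are independent in cohomology. ∎

### Proof of part (a)

All coefficient groups are now $\mathcal P$-groups. By Lemma 13, every moment of every $|\mathrm{Hom}(X_n,G)|$ is bounded.

**Step 1: atoms.** An *atom* is a block of excess $0$ that carries a cochain with values in some $\mathcal P$-group. For an atom $B=(\Gamma,S)$, let $K_B$ be the $\mathcal P$-part of $\mathbb Z^\Gamma$ modulo the rows of $D_{S,\Gamma}$. Then $\mathrm{Hom}(K_B,G)$ is the group of cochains supported in $\Gamma$ with $\delta f=0$ on $S$.

In particular, $B$ carries the canonical $K_B$-valued cochain. By (6), $1<|K_B|\le(d+1)^d$. So there is one $\mathcal P$-group $G_0$ such that every atom carries a $G_0$-valued cochain.

For atoms, write $B'\le B$ if $\Gamma'\subseteq\Gamma$ and $S'$ consists of the faces of $S$ containing a ridge of $\Gamma'$. If $B$ is present, then so is $B'$. A $G_0$-valued cochain carried by $B'$ lies in $\mathrm{Hom}(K_B,G_0)$ and determines $B'$. So at most $C_0$ atoms lie below any atom, for a constant $C_0$.

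For each group $A$ in the theorem, define $\phi_A$ on atoms recursively by
$$\sum_{B'\le B}\phi_A(B')=\mathbf 1_{K_B\cong A}.$$
It is bounded and integer-valued. For $B$ of size $k$, put
$$\omega(B)=\frac{\Delta(B)^2e^{-dk}}{|\mathrm{Aut}\,B|},\qquad\lambda_A=\sum_{B}\omega(B)\phi_A(B).\tag{12}$$
Here $\mathrm{Aut}\,B$ is the group of vertex permutations preserving $B$, and the sum is over isomorphism types of atoms. The $\lambda_A$ will be the means of the $Z_A^*$.

By Lemma 4, $\omega(B)$ is the limiting expected number of present copies of $B$. Distinct present atoms of size $k$ give distinct classes of weight $k$ in $H^{d-1}(T;G_0)$. By Proposition 9, the sum of $\omega(B)$ over types of size $k$ is at most $Ce^{-ck}$. So (12) converges absolutely.

**Step 2: a good event.** Choose $k_n\to\infty$, with $k_n\le\log n$, slowly enough that both of the following hold:

- Lemma 4 holds uniformly for sizes up to $k_n^2$;
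- with probability $1-o(1)$, every set of at most $k_n+1$ faces of $T$ has nonnegative excess.

The second condition can be arranged by (3). Call an atom *small* if its size is at most $k_n$. Let $N$ count the small present atoms, and put
$$Z_A=\sum_{B\text{ small and present}}\phi_A(B),\qquad Z=(Z_A)_A.$$
We have $|Z_A|\le CN\le C|\mathrm{Hom}(X_n,G_0)|$, so these variables have bounded moments.

Fix $G$ and a sufficiently small $\varepsilon$. Let $\mathcal G$ be the event that:

- the excess condition above holds;
- every class in $H^{d-1}(T;G)$ has a type;
- with coefficients in $G_0^2$ or in any quotient of $G$, no cohomology class of $T$ has weight in $(k_n,\varepsilon n^d]$.

By Propositions 9 and 10, $\mathbb P(\mathcal G)\to1$. By the moment bounds, $\mathcal G^c$ contributes $o(1)$ to the expectations below.

Work on $\mathcal G$. Let $f$ be a cocycle of $T$ whose support $\Gamma$ has at most $k_n$ ridges. By (F3) and Lemma 5(ii), $\Gamma$ splits into blocks whose faces lie in $T$. Each has excess at least $0$ by the excess condition, and at most $0$ by the hypothesis on $\mathcal P$. So they are atoms.

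These atoms are vertex-disjoint, since otherwise their union would have negative excess. They are also present. Indeed, a further face of $T$ containing a ridge of $\Gamma$ would contain two, would add no vertex, and would make the excess negative.

Now suppose two small present atoms share a vertex. The pair of cochains they carry is a $G_0^2$-valued cocycle. Its support has at most $2k_n$ ridges, and hence at most $k_n$ by the gap in weights. This support cannot be split into vertex-disjoint parts. So both atoms lie below one small present atom.

Thus the maximal small present atoms are vertex-disjoint, and each small present atom lies below exactly one of them. By Lemma 5(i), two atoms below the same atom cannot be vertex-disjoint. We conclude:

1. $Z_A$ counts the maximal small present atoms with $K_B\cong A$.
2. Two small present atoms lie below different maximal ones if and only if they are vertex-disjoint.
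3. Put $K(z)=\bigoplus_AA^{z_A}$. The classes in $H^{d-1}(T;G/H)$ of weight at most $\varepsilon n^d$ correspond bijectively to $\mathrm{Hom}(K(Z),G/H)$.

For statement 3, the minimal representative of such a class is supported in the maximal atoms. Conversely, take one cocycle on each maximal atom and add them one at a time. The gap in weights shows that every partial sum has support size at most $k_n$.

**Step 3: the Poisson limit.** On $\mathcal G$, statements 1 and 2 show that the number of $m$-tuples of distinct maximal atoms with groups $A_1,\dots,A_m$ equals
$$\sum\phi_{A_1}(B_1)\cdots\phi_{A_m}(B_m).$$
The sum is over tuples of vertex-disjoint small present atoms. Apply Lemma 4 to their unions. By the absolute convergence of (12), the expectation tends to $\lambda_{A_1}\cdots\lambda_{A_m}$.

So $\lambda_A\ge0$, and by the method of factorial moments $Z$ converges in law to the vector $Z^*$ of independent Poisson variables with these means.

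**Step 4: conditional moments.** Let $\Psi$ be a polynomial. Expand $\Psi(Z)$ as a sum, with bounded coefficients, of indicators that small atoms $B_1,\dots,B_m$ are all present, where $m\le\deg\Psi$.

For each such tuple, each $H\le G$, and each $G/H$-valued cochain $\bar f$ with support size at most $k_n$, apply Proposition 12 with
$$Y=Y_{\bar f}\cap Y_{B_1}\cap\dots\cap Y_{B_m}.$$
This set omits $O(nk_n)$ faces. The errors sum to at most
$$C\sum_H\mathbb E\big[\mathcal N\,|\mathrm{Hom}(X_n,G/H)|\,(1+N)^{\deg\Psi}\big]+n^{O(k_n)}e^{-cn^d},$$
which is $o(1)$ by Cauchy–Schwarz.

Put $M_G(z)=\sum_{H\le G}|\mathrm{Hom}(K(z),G/H)|$. By statement 3 and uniform integrability,
$$\mathbb E\big[|\mathrm{Hom}(X_n,G)|\,\Psi(Z)\big]=\mathbb E\big[M_G(Z)\Psi(Z)\mathbf 1_{\mathcal G}\big]+o(1)\longrightarrow\mathbb E\big[M_G(Z^*)\Psi(Z^*)\big].$$

The measure $M_G(z)\mathbb P(Z^*=z)$ has finite exponential moments, so it is determined by its moments. The classical method of moments gives
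$$\mathbb E\big[|\mathrm{Hom}(X_n,G)|\ \big|\ Z=z\big]\longrightarrow M_G(z)\tag{13}$$
whenever $\mathbb P(Z^*=z)>0$. Note that $Z$ does not depend on $G$.

**Step 5: identifying the law.** We use two published facts.

- If $X$ is Cohen–Lenstra distributed, then $\mathbb E|\mathrm{Sur}(X,G)|=1$ for every $\mathcal P$-group $G$ [W2, Lemma 3.2].
- Let $X',X'_1,X'_2,\dots$ be random finite abelian $\mathcal P$-groups. If $\mathbb E|\mathrm{Sur}(X'_n,G)|\to\mathbb E|\mathrm{Sur}(X',G)|=O(|\wedge^2G|)$ for all $G$, then $X_n'\to X'$ in law [W1; W3, Theorem 2.5].

By the first fact, the Cohen–Lenstra law weighted by $|\mathrm{Sur}(\cdot,K(z))|$ is a probability law. Let $X^{(z)}$ have this law.

Classify maps to $K(z)\times G$ by their image. The first fact then shows that $\mathbb E|\mathrm{Hom}(X^{(z)},G)|$ is the number of subgroups of $K(z)\times G$ projecting onto $K(z)$. Those meeting $G$ in $H$ correspond to $\mathrm{Hom}(K(z),G/H)$. So this moment equals $M_G(z)$.

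Likewise, $\mathbb E|\mathrm{Sur}(X^{(z)},G)|$ counts the subgroups projecting onto both factors. It equals
$$\sum_{K'\le K(z)}|\mathrm{Sur}(G,K(z)/K')|\le C_z|K(z)|^{\mathrm{rank}\,G}=O_z(|\wedge^2G|),$$
where we used $|\wedge^2G|\ge2^{\binom{\mathrm{rank}\,G}2}$.

Möbius inversion over subgroups turns (13) into convergence of Sur-moments. Hence $X_{n,\mathcal P}$, conditioned on $Z=z$, converges in law to $X^{(z)}$. Averaging over $z$ gives the stated probability law.

If all $\kappa_d(p)<0$, there are no atoms, so $K=0$. Otherwise Lemma 5(iii) supplies an atom $B$. On $\mathcal G$ we have $N\le C_0\sum_AZ_A$, so $\sum_A\lambda_A\ge\omega(B)/C_0>0$. The trivial group then has limiting probability $c_{\mathcal P}\,\mathbb P(K=0)<c_{\mathcal P}$. ∎

## 8. Proof of Corollary 2

Parts (ii)–(iv) follow from Theorem 1 and Proposition 7.

For (i), let $d=2$ and $2\in\mathcal P$. Theorem 1(a) applies by Proposition 7. The atoms are the blocks of Lemma 6. Each has $K_B=\mathbb Z/2$, and none lies strictly below another, since nonzero kernel vectors have full support.

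So $K=(\mathbb Z/2)^{Z^*}$, where $Z^*$ is Poisson with mean $\lambda=\sum_B\omega(B)$. Since $K$ is a $2$-group, the limit law factors over primes. The displayed formula follows from $|\mathrm{Sur}(G,(\mathbb Z/2)^z)|=\prod_{i<z}(2^m-2^i)$.

It remains to compute $\lambda$. It is four times the exponential generating function of the vertex-labelled structures of Lemma 6, evaluated at $x=e^{-2}$. For $y=te^{-t}$, we use the classical Lagrange identities
$$\sum_{j\ge0}a(j+a)^{j-1}\frac{y^j}{j!}=e^{at},\qquad\sum_{j\ge0}(j+a)^j\frac{y^j}{j!}=\frac{e^{at}}{1-t}.$$

A vertex off the cycle with $j$ children has $(j+1)^{j-1}$ choices of link tree. So the generating function $y$ of a pendant subtree satisfies $y=xe^t$, which means $t=xe^{2t}$. The series $t(x)$ has radius of convergence $1/(2e)>e^{-2}$. Its value at $e^{-2}$ is the root in $(0,\frac12)$.

A cycle vertex with $j$ children has $(j+2)^j$ link trees. So it contributes $xe^{2t}/(1-t)=s$. Exactly $2(j+2)^{j-1}$ of these trees link the two cycle edges, and they contribute $xe^{2t}=t$. A vertex of a $3$-cycle therefore contributes $s-t=st$. Summing over odd cycle lengths gives
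$$\lambda=4\Big(\frac{(st)^3}{6}+\sum_{j\ge5,\ j\text{ odd}}\frac{s^j}{2j}\Big)=-\log(1-2t)-2s-\tfrac23s^3(1-t^3).\qquad∎$$
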